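\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\begin{document}

\title{Stability and Indecomposability of Tensor Products of Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the sublattices of a tensor product of semistable lattices that attain the maximal slope. Regarding the degree of a sublattice as a function of the quadratic forms on the two factors, we describe its critical points by weighted spherical $2$-designs and bound the degree in terms of its Hessian. It follows that the tensor product of two stable Euclidean lattices is stable. A parallel argument shows that the tensor product of two orthogonally indecomposable lattices is indecomposable, which Kitaoka had obtained under assumptions on minimal vectors. Over a number field, each of these two statements holds if and only if the field has no proper extension unramified at all finite primes.
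\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The tensor product of two Euclidean lattices is easy to define, but its geometry is hard to read off from the factors. Already the shortest vectors of $L\otimes M$ need not be of the form $x\otimes y$. They are when one factor has rank at most $43$, whereas examples of Steinberg show that this fails from rank $292$ on (see \cite[Chapter 7]{KitBook} and the discussion in \cite{GR}).

Beginning in the 1970s, Kitaoka studied how orthogonal decompositions behave under this operation. By a theorem of Eichler and Kneser \cite{Kne}, a lattice is in a unique way an orthogonal sum of indecomposable ones. The basic question is therefore whether $L\otimes M$ is indecomposable when $L$ and $M$ are. Kitaoka obtained positive answers through minimal vectors \cite{KitV,KitBook}. His results assume that $L$ is of \emph{$E$-type}, meaning that the minimal vectors of every product $L\otimes M$ are split, and they impose conditions on the span of the minimal vectors of $L$. In view of Steinberg's examples, this approach cannot cover all lattices.

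A second line of research comes from the slopes of Stuhler \cite{Stu} and Grayson \cite{Gra}. A lattice of covolume $1$ is \emph{semistable} if all its sublattices have covolume at least $1$. It is \emph{stable} if the inequality is strict for all non-zero sublattices of smaller rank. In 1997 Bost conjectured that tensor products of semistable lattices are semistable, also over number fields. This was proved up to logarithmic error terms \cite{Chen,And,GR,BC}, in small ranks \cite{BC}, and in the presence of suitable group actions \cite{CN,Rem}. A proof in general, in the wider setting of adelic curves, has recently been announced by Chen and Yuan \cite{CY}.

Semistability is an inequality, and it does not tell us when equality occurs. For vector bundles on a compact Riemann surface, the theorem of Narasimhan and Seshadri \cite{NS} answers this question as well: a product of stable bundles is a direct sum of stable bundles. For lattices we know of no general result of this kind.

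The aim of this paper is to settle both questions. We prove that \emph{the tensor product of two stable Euclidean lattices is stable}, and that \emph{the tensor product of two indecomposable Euclidean lattices is indecomposable}. There is no restriction on the ranks, and the quadratic forms need not be rational. Over a number field, each statement holds exactly when the field has no proper extension unramified at all finite primes (Theorem~\ref{thm:final}). Over every number field we describe all cases of equality in Bost's inequality, and we show that a product of stable lattices is an orthogonal sum of stable ones (Theorem~\ref{thm:equality}).

The method has a parallel in the work of Coulangeon and Sch\"urmann on the energy of periodic sets \cite{CS}. They expand the energy in exponential coordinates on the space of quadratic forms, recognize the vanishing of the gradient as a weighted $2$-design condition, and then study the Hessian. We treat the degree of a fixed sublattice of $L\otimes M$ in the same way. The design condition turns out to control the sign of the degree, and in the case of equality the Hessian is forced to degenerate. Together these two facts determine the shape of the sublattice.

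Some ideas are borrowed. The design condition is a moment map equation in the sense of Kempf and Ness \cite{KN}, and invariant theory was brought to bear on Bost's conjecture in \cite{Chen,BC}. Deforming a lattice until it ceases to be stable, and then using induction on the rank, is the strategy of \cite{SW,RS}. The decomposition of commuting operators that share one tensor factor is familiar from quantum information theory \cite{BV}. To keep the paper self-contained we include a proof of Bost's inequality itself (Theorem~\ref{thm:semistable}), for which we claim no priority.

\medskip

Section~\ref{sec:prelim} gathers what we need about degrees and about sublattices of maximal slope. The expansion of the degree is computed in Section~\ref{sec:expansion}, and Section~\ref{sec:critical} deals with critical points. Section~\ref{sec:example} presents the example that limits our results over number fields. The Hessian is analyzed in Section~\ref{sec:hessian}, and Section~\ref{sec:summands} carries the argument over to orthogonal summands. In Section~\ref{sec:conclusion} we assemble the main theorems and discuss two problems that we leave open.

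\section{Preliminaries on lattices and slopes}\label{sec:prelim}

Throughout, $K$ is a number field with ring of integers $\OO_K$, and $\sigma$ denotes an embedding of $K$ into $\C$. We call an extension of $K$ \emph{unramified} if it is unramified at all finite primes. For operators on a Hermitian space, $\|\cdot\|$ is the Hilbert--Schmidt norm.

\begin{defn}
A \emph{lattice} over $K$ is a finitely generated projective $\OO_K$-module $L$, together with positive definite Hermitian forms on the spaces $L_\sigma=L\otimes_\sigma\C$ that are compatible with complex conjugation. For $K=\Q$ this is a Euclidean lattice.
\end{defn}

For a finite extension $K'$ of $K$ we write $L_{K'}$ for the lattice $L\otimes\OO_{K'}$. A \emph{subspace} of $L$ is a $K$-subspace $U$ of $L\otimes K$. We identify it with the saturated sublattice $L\cap U$, and we equip $L/U$ with the quotient forms. Once $\sigma$ is specified, $P_U$ denotes the orthogonal projector of $L_\sigma$ onto $U_\sigma$.

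\subsection*{Degrees}

The \emph{degree} of a lattice $L$ of rank one is
\[
\deg L=\frac{1}{[K:\Q]}\Bigl(\log|L/\OO_Kx|-\sum_\sigma\log\|x\|_\sigma\Bigr),
\]
where $x$ is any non-zero element of $L$. In general $\deg L$ is the degree of the top exterior power of $L$, and $\mu(L)=\deg L/\rk L$ is the \emph{slope}. Over $\Q$, the degree is minus the logarithm of the covolume. Degrees do not change under field extensions, and
\[
\deg L=\deg U+\deg L/U,\qquad \deg(L\otimes M)=\rk M\,\deg L+\rk L\,\deg M .
\]

\begin{defn}
A lattice $L$ is \emph{semistable} if $\deg U\le\mu(L)\dim U$ for every subspace $U$. In that case, a subspace for which equality holds is called \emph{tight}. A semistable lattice is \emph{stable} if $0$ and $L$ are its only tight subspaces. It is \emph{absolutely stable} if $L_{K'}$ is stable for every finite extension $K'$.
\end{defn}

These notions are unaffected by scaling the forms, so we may always normalize the degree to be $0$. We use the following standard facts (see \cite{Stu,Gra} and \cite[\S 1]{BC}).
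\begin{enumerate}
\item[(F1)] For each real $c$, only finitely many subspaces of $L$ have degree at least $c$.
\item[(F2)] There is a constant $c(K,n)$ such that every non-zero lattice $L$ over $K$ of rank at most $n$ contains a line of degree at least $\mu(L)-c(K,n)$ (Minkowski's theorem).
\item[(F3)] Every lattice has a unique filtration by subspaces whose successive quotients are semistable with strictly decreasing slopes. This \emph{canonical filtration} commutes with field extensions. In particular, $L_{K'}$ is semistable if and only if $L$ is.
\end{enumerate}

The next lemma is the parallelogram inequality of Stuhler and Grayson, with a remainder term.

\begin{lemma}\label{lem:para}
For any subspaces $U$ and $W$ of a lattice $L$,
\begin{equation}\label{eq:para}
\deg(U+W)+\deg(U\cap W)-\deg U-\deg W\;\ge\;\frac{1}{4[K:\Q]}\sum_\sigma\bigl\|[P_U,P_W]\bigr\|_\sigma^2 .
\end{equation}
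If the left-hand side vanishes, then moreover $(L\cap U)+(L\cap W)=L\cap(U+W)$.
\end{lemma}

\begin{proof}
Passing to $L/(U\cap W)$ changes neither side, so assume $U\cap W=0$. Let $\iota$ be the index of $(L\cap U)\oplus(L\cap W)$ in $L\cap(U+W)$, and let $\theta_{\sigma,k}\in(0,\pi/2]$ be the principal angles between $U_\sigma$ and $W_\sigma$. The left-hand side of \eqref{eq:para} equals
\[
\frac{1}{[K:\Q]}\Bigl(\log\iota-\sum_{\sigma,k}\log\sin\theta_{\sigma,k}\Bigr).
\]
Both assertions follow, because $-\log\sin\theta\ge\frac12\cos^2\theta$ and
$\|[P_U,P_W]\|_\sigma^2=2\sum_k\cos^2\theta_{\sigma,k}\sin^2\theta_{\sigma,k}$.
\end{proof}

Let $0=Y_0\subset\dots\subset Y_s=L$ be a filtration by subspaces, and let $\gr_iU$ be the image of $U\cap Y_i$ in the lattice $Y_i/Y_{i-1}$. Applying the lemma to $U\cap Y_i$ and $Y_{i-1}$ and summing over $i$ gives
\begin{equation}\label{eq:graded}
\deg U\le\sum_{i=1}^s\deg\gr_iU .
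\end{equation}
In particular, $L$ is semistable if all the $Y_i/Y_{i-1}$ are semistable of the same slope.

\subsection*{Tight subspaces}

\begin{proposition}\label{prop:tight}
Let $L$ be semistable of degree $0$, and let $U$ and $W$ be tight subspaces.
\begin{enumerate}
\item The subspaces $U+W$ and $U\cap W$ are tight, the projectors $P_U$ and $P_W$ commute at every $\sigma$, and $(L\cap U)+(L\cap W)$ is saturated.
\item The lattices $U$ and $L/U$ are semistable of degree $0$, and $U\cap W$ and $(U+W)/U$ are tight in them.
\item There is a finite unramified Galois extension of $K$ over which every tight subspace of every $L_{K'}$ is defined.
\end{enumerate}
\end{proposition}

\begin{proof}
The left-hand side of \eqref{eq:para} is at most $0$. This gives (1), and (2) follows from the additivity of degrees.

Commuting projectors are simultaneously diagonalizable. So $L$ has at most $2^{\rk L}$ tight subspaces over an algebraic closure of $K$, and all of them are defined over one finite Galois extension $K'$. The group $\Gal(K'/K)$ preserves degrees and hence permutes them. Let $U$ be one of them, and let $\theta$ lie in the inertia group of a prime $\mathfrak p$ of $K'$. Then $U$ and $\theta U$ have the same reduction modulo $\mathfrak p$. By (1), the reduction of $U+\theta U$ is the sum of the two reductions, so $\dim(U+\theta U)=\dim U$ and $\theta U=U$. Thus $U$ is fixed by all inertia groups, which proves (3).
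\end{proof}

\subsection*{Flags and the canonical filtration}

By the \emph{degrees of a complete flag} of subspaces we mean the degrees of its successive quotients.

\begin{lemma}\label{lem:flag}
A semistable lattice of degree $0$ and rank at most $n$ has a complete flag whose degrees are at most $C(K,n)=n\,c(K,n)$ in absolute value.
\end{lemma}

\begin{proof}
All quotients of the lattice have non-negative slope. Repeated use of (F2) therefore yields a flag whose degrees are at least $-c(K,n)$. Their sum is $0$.
\end{proof}

\begin{lemma}\label{lem:operator}
Let $X$ be a lattice having a complete flag with degrees $\gamma_1,\dots,\gamma_D$, and fix $\sigma$. There is a self-adjoint operator $H$ on $X_\sigma$ such that
\[
\Tr H=\deg X,\qquad \Tr H^2\le\sum_t\gamma_t^2,\qquad \deg U\le\Tr(HP_U)\ \text{ for all subspaces }U .
\]
\end{lemma}

\begin{proof}
Let $(Y_i)$ be the canonical filtration, with slopes $h_1>\dots>h_s$, and put
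\[
H=h_s\cdot 1+\sum_{i<s}(h_i-h_{i+1})P_{Y_i}.
\]
The eigenvalues of $H$ are the $h_i$, with multiplicities $\rk Y_i/Y_{i-1}$, so $\Tr H=\deg X$. By \eqref{eq:graded},
\[
\deg U\le\sum_ih_i\dim\gr_iU=h_s\dim U+\sum_{i<s}(h_i-h_{i+1})\dim(U\cap Y_i).
\]
This is at most $\Tr(HP_U)$, since $\dim(U\cap Y_i)\le\Tr(P_{Y_i}P_U)$.

Applying \eqref{eq:graded} to the given flag shows that $\deg Y_i$ is at most the sum of the $\dim Y_i$ largest $\gamma_t$. Arrange the $\gamma_t$ and the eigenvalues $\eta_t$ of $H$ in non-increasing order. Then
\[
\Tr H^2=h_s\deg X+\sum_{i<s}(h_i-h_{i+1})\deg Y_i\le\sum_t\eta_t\gamma_t ,
\]
and the Cauchy--Schwarz inequality completes the proof.
\end{proof}

\section{The degree of a subspace of a tensor product}\label{sec:expansion}

In this section and the next, $K$ is totally imaginary, $L$ and $M$ are lattices of degree $0$ and ranks $e$ and $f$, and $N$ is a subspace of $L\otimes M$ of dimension $r$. We fix an embedding $\sigma$ and write $E=L_\sigma$, $F=M_\sigma$ and $P=P_N$.

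For $g=(g_1,g_2)\in G=\SL(E)\times\SL(F)$, let $L^g$ and $M^g$ be the lattices obtained by replacing the norms at $\sigma$ with $\|g_1x\|$ and $\|g_2y\|$, and the norms at $\bar\sigma$ with their conjugates. They still have degree $0$. If $\omega$ is a unit vector spanning $\bigwedge^rN_\sigma$, the degree of $N$ in $L^g\otimes M^g$ is
\[
\phi(g)=\deg N-\kappa\log\bigl\|{\textstyle\bigwedge^r}(g_1\otimes g_2)\,\omega\bigr\|,\qquad\kappa=\frac{2}{[K:\Q]} .
\]
As $g$ tends to a given point of $G$, the degrees of all subspaces of $L^g$ and $M^g$ converge uniformly. Hence semistability of these two lattices is a closed condition on $g$. By (F1), stability is an open condition.

Let $S$ and $T$ be self-adjoint operators of trace zero on $E$ and $F$, and put $Z=S\otimes1+1\otimes T$. Then $\|\bigwedge^r(e^{tZ})\omega\|^2$ is a sum of exponentials in $t$ with non-negative coefficients. So
\begin{equation}\label{eq:concave}
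t\longmapsto\phi(e^{tS},e^{tT})\quad\text{is concave.}
\end{equation}
The same squared norm is the determinant of $Pe^{2tZ}P$ on $N_\sigma$. Expanding its logarithm gives
\begin{equation}\label{eq:taylor}
\phi(e^S,e^T)=\deg N-\kappa\Tr(ZP)-\frac{\kappa}{2}\bigl\|[Z,P]\bigr\|^2+o(\|Z\|^2).
\end{equation}

We denote by $\tau$ the trace normalized by $\tau(1)=1$, on whichever space is under consideration, and by $\Tr_E$ and $\Tr_F$ the partial traces. Write
\begin{equation}\label{eq:split}
P=\rho\cdot1+A\otimes1+1\otimes B+R,
\end{equation}
where
\[
\rho=\frac{r}{ef},\qquad A=\frac1f\Tr_FP-\rho,\qquad B=\frac1e\Tr_EP-\rho .
\]
The operators $A$ and $B$ have trace zero and operator norm at most $1$, and both partial traces of $R$ vanish. The four terms of \eqref{eq:split} are mutually orthogonal. The linear term of \eqref{eq:taylor} becomes
\begin{equation}\label{eq:grad}
-\kappa\,ef\,\bigl(\tau(SA)+\tau(TB)\bigr).
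\end{equation}
We measure the size of the gradient by $\Gamma=\bigl(\tau(A^2)+\tau(B^2)\bigr)^{1/2}$, which is at most $1$.

\section{Critical points}\label{sec:critical}

We call $N$ \emph{critical} if the linear term \eqref{eq:grad} vanishes for all $S$ and $T$. Take an orthonormal basis of $N_\sigma$ and write each basis vector in its singular value decomposition $\sum_ks_k\,x_k\otimes y_k$. Collect all the unit vectors $\pm x_k$ and $\pm ix_k$, with weights $s_k^2$, into a weighted set $\mathcal X\subset E$. Define $\mathcal Y\subset F$ in the same way.

\begin{proposition}\label{prop:design}
For $N\ne0$ the following are equivalent:
\begin{enumerate}
\item $N$ is critical;
\item $\Tr_FP$ and $\Tr_EP$ are scalar operators;
\item $\mathcal X$ and $\mathcal Y$ are weighted spherical $2$-designs in the real spaces underlying $E$ and $F$.
\end{enumerate}
\end{proposition}

\begin{proof}
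By \eqref{eq:grad}, criticality means $A=B=0$, which is (2). The set $\mathcal X$ is centrally symmetric, and the weighted sum of $(\operatorname{Re}\langle x,u\rangle)^2$ over $x\in\mathcal X$ equals $2\langle u,(\Tr_FP)u\rangle$. So $\mathcal X$ is a $2$-design exactly when $\Tr_FP$ is scalar. The same applies to $\mathcal Y$.
\end{proof}

A critical subspace cannot have positive degree. More precisely, we have the following estimate.

\begin{proposition}\label{prop:gradient}
If $L$ and $M$ have complete flags whose degrees are at most $C$ in absolute value, then $\deg N\le\sqrt2\,ef\,C\,\Gamma$.
\end{proposition}

\begin{proof}
For $m\ge1$ consider the lattice $X=L^{\otimes m}\otimes M^{\otimes m}$, of degree $0$ and rank $(ef)^m$. The given flags induce a lexicographic flag of $X$. Its degrees are the sums of $2m$ degrees chosen independently, one from each factor. The degrees of each given flag have mean $0$, so those of the flag of $X$ have mean square at most $2mC^2$. The operator $H$ of Lemma~\ref{lem:operator} therefore satisfies $\tau(H)=0$ and $\tau(H^2)\le2mC^2$.

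For $1\le i,j\le m$, let $N_{ij}\subset X$ be the subspace obtained by placing $N$ in the $i$th factor $L$ and the $j$th factor $M$, and taking the whole space in all other factors. Its degree is $(ef)^{m-1}\deg N$. Let $\bar P$ be the mean of the $m^2$ projectors $P_{N_{ij}}$. Averaging the inequalities $\deg N_{ij}\le\Tr(HP_{N_{ij}})$ gives
\[
\deg N\le ef\,\tau\bigl(H(\bar P-\rho)\bigr).
\]
By \eqref{eq:split}, with indices indicating the factors on which an operator acts,
\[
\bar P-\rho=\frac1m\sum_iA_i+\frac1m\sum_jB_j+\frac1{m^2}\sum_{i,j}R_{ij}.
\]
All summands are mutually orthogonal, because the traces of $A$ and $B$ and the partial traces of $R$ vanish. Hence $\tau((\bar P-\rho)^2)=\Gamma^2/m+\tau(R^2)/m^2$. By Cauchy--Schwarz,
\[
\deg N\le\sqrt2\,ef\,C\,\bigl(\Gamma^2+\tau(R^2)/m\bigr)^{1/2},
\]
and we let $m$ tend to infinity.
\end{proof}

This yields the statement conjectured by Bost (see \cite{CY}).

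\begin{theorem}\label{thm:semistable}
Over any number field, the tensor product of two semistable lattices is semistable.
\end{theorem}

\begin{proof}
By (F3) we may assume that $K$ is totally imaginary, and we normalize $\deg L=\deg M=0$. We use induction on $e+f$. If $L$ has a tight subspace $U\ne0,L$, then $U\otimes M$ and $(L/U)\otimes M$ are semistable of slope $0$ by induction, and so is $L\otimes M$. The same holds with $L$ and $M$ exchanged. Thus in any counterexample of ranks $e$ and $f$, both factors are stable.

Suppose that $\deg N>0$. We claim that $L^g$ and $M^g$ are stable whenever $\phi(g)>0$. By the polar decomposition we may take $g=(e^S,e^T)$. By \eqref{eq:concave}, $\phi$ is positive along the path $(e^{tS},e^{tT})$, $0\le t\le1$. On this path, the points where both lattices are semistable are therefore exactly the points where both are stable. This set is closed, open and non-empty, which proves the claim.

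Let $\Gamma(g)$ be the quantity $\Gamma$ computed for $N$ in $L^g\otimes M^g$. Lemma~\ref{lem:flag} and Proposition~\ref{prop:gradient} give a constant $C'=C'(K,e,f)\geq 0$ with
\begin{equation}\label{eq:bound}
\phi(g)\le C'\,\Gamma(g)\le C'\qquad\text{for all }g\in G .
\end{equation}
The function $\delta(g)=\log\Tr(g_1g_1^*)+\log\Tr(g_2g_2^*)$ is proper on $G$ and minimal at the identity. So for $\varepsilon>0$ the function $\phi-\varepsilon\delta$ attains its maximum at some point $g$, and $\phi(g)\ge\deg N$.

Identify $L^g_\sigma$ and $M^g_\sigma$ isometrically with $E$ and $F$ by means of $g_1$ and $g_2$, and let $A$ and $B$ be the operators of \eqref{eq:split} at this point. Consider the curve $(e^{tA}g_1,e^{tB}g_2)$. At $t=0$ the derivative of $\phi$ is $-\kappa ef\,\Gamma(g)^2$ by \eqref{eq:grad}, while that of $\delta$ is at most $4$ in absolute value. Hence $\kappa ef\,\Gamma(g)^2\le4\varepsilon$. For small $\varepsilon$ this contradicts \eqref{eq:bound} and $\phi(g)\ge\deg N>0$.
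\end{proof}

\section{The example of an unramified extension}\label{sec:example}

Over a general number field, a product of stable lattices need not be stable. Let $K'/K$ be an unramified extension of degree $n\ge2$. We regard $L=\OO_{K'}$ as a lattice over $K$, with the standard Hermitian form on each $K'\otimes_\sigma\C=\C^n$.

\begin{proposition}\label{prop:example}
The lattice $L$ is stable, and it is not an orthogonal sum of two non-zero sublattices. The lattice $L\otimes L$ is such a sum, and it is not stable.
\end{proposition}

\begin{proof}
Let $K''$ be the Galois closure of $K'/K$. Since $\OO_{K'}$ is \'etale over $\OO_K$, the lattice $L_{K''}$ is the standard lattice $\OO_{K''}^n$, which is semistable of degree $0$. The coordinate lines are tight, so by Proposition~\ref{prop:tight}(1) every tight subspace is a coordinate subspace. The group $\Gal(K''/K)$ permutes the coordinate lines transitively. Hence $L$ is stable. An orthogonal summand of a semistable lattice is tight, so $L$ has no proper one.

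The \'etale algebra $\OO_{K'}\otimes_{\OO_K}\OO_{K'}$ contains the idempotent of the diagonal. Multiplication by it is an orthogonal projector of rank $n<n^2$ at every $\sigma$. Its image is an orthogonal summand of $L\otimes L$, and is therefore tight.
\end{proof}

\section{The Hessian of a tight subspace}\label{sec:hessian}

We keep the notation of Section~\ref{sec:expansion}. By \eqref{eq:taylor}, the Hessian of $\phi$ in the directions that deform $L$ alone is a negative multiple of
\[
\mathcal H_\sigma(S)=\bigl\|[S\otimes1,P]\bigr\|^2 .
\]
We use this formula for all $S\in\End(E)$. The projector $P$ itself supplies natural directions in which to test this form. Let $u_{kl}$ be the matrix units of an orthonormal basis of $F$, and write
\[
P=\sum_{k,l}a^\sigma_{kl}\otimes u_{kl},\qquad a^\sigma_{kl}\in\End(E),\qquad (a^\sigma_{kl})^*=a^\sigma_{lk}.
\]

\begin{proposition}\label{prop:hessian}
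If $L$ and $M$ are semistable of degree $0$, then every subspace $N$ of $L\otimes M$ satisfies
\[
\deg N\le-\frac{1}{8f\,[K:\Q]}\sum_\sigma\sum_{k,l}\mathcal H_\sigma(a^\sigma_{kl}).
\]
\end{proposition}

\begin{proof}
In $L\otimes M\otimes M$, let $U=N\otimes M$, and let $W$ be the image of $U$ under the exchange of the last two factors. Both have degree $f\deg N$. By Theorem~\ref{thm:semistable}, applied twice, $U+W$ and $U\cap W$ have non-positive degree. Moreover
\begin{equation}\label{eq:commutator}
[P_U,P_W]=\sum_{k,l}[P,a^\sigma_{kl}\otimes1]\otimes u_{kl}
=\sum_{k,l,k',l'}[a^\sigma_{k'l'},a^\sigma_{kl}]\otimes u_{k'l'}\otimes u_{kl},
\end{equation}
so that $\|[P_U,P_W]\|_\sigma^2=\sum_{k,l}\mathcal H_\sigma(a^\sigma_{kl})$. Now apply Lemma~\ref{lem:para}.
\end{proof}

For a tight subspace, the Hessian thus vanishes in all the directions $a^\sigma_{kl}$. Combined with the design condition, this leaves very little freedom.

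\begin{proposition}\label{prop:shape}
Let $L$ and $M$ be stable of degree $0$, and let $N\ne0,L\otimes M$ be tight. Then there are a finite extension $K'$ of $K$, a decomposition $L\otimes K'=L_1\oplus\dots\oplus L_s$ into non-zero subspaces, and subspaces $M_1,\dots,M_s$ of $M_{K'}$ of a common dimension $d$, with $0<d<f$, such that
\[
N\otimes K'=\bigoplus_{i=1}^sL_i\otimes M_i .
\]
\end{proposition}

\begin{proof}
Fix $\sigma$. By Proposition~\ref{prop:hessian} and \eqref{eq:commutator}, the operators $a^\sigma_{kl}$ commute. They form a family closed under adjoints, so $E$ is the orthogonal sum of their joint eigenspaces $E_1,\dots,E_s$. Consequently
\[
P=\sum_ip_i\otimes q_i ,
\]
where $p_i$ is the orthogonal projector onto $E_i$ and the $q_i$ are pairwise distinct operators on $F$. Since $P$ is an orthogonal projector, so is each $q_i$. If $F_i$ denotes its image, then $N_\sigma=\bigoplus_iE_i\otimes F_i$.

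For $g$ near the identity, $L^g$ and $M^g$ are stable, so $\phi(g)\le0=\deg N$ by Theorem~\ref{thm:semistable}. Hence $N$ is critical. By Proposition~\ref{prop:design}, the operator
\[
\Tr_FP=\sum_i(\dim F_i)\,p_i
\]
is scalar. So all the $F_i$ have the same dimension $d=r/e$, and $0<d<f$.

It remains to see that the $E_i$ and $F_i$ are algebraic. For $0\ne x\in E$ we have
\[
\{y\in F: x\otimes y\in N_\sigma\}=\bigcap_{i\,:\,p_ix\ne0}F_i .
\]
The $F_i$ are distinct and of dimension $d$. So this space has dimension $d$ exactly when $x$ lies in some $E_i$, and it then equals $F_i$. This describes the pairs $(E_i,F_i)$ in terms of $N_\sigma$ alone, without reference to the Hermitian forms. The group $\Aut(\C/\sigma K)$ preserves $N_\sigma$ and therefore permutes these finitely many pairs. The entries of the reduced echelon bases of $E_i$ and $F_i$, taken with respect to $K$-bases of $L\otimes K$ and $M\otimes K$, then have finite orbits and are algebraic. We take for $K'$ the field they generate over $K$.
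\end{proof}

\section{Orthogonal summands}\label{sec:summands}

In this section $K$ is arbitrary and no semistability is assumed. A \emph{projector} of a lattice $L$ is an idempotent of $\End_{\OO_K}(L)$ that is self-adjoint at every $\sigma$. Projectors correspond to orthogonal summands. A non-zero lattice is \emph{indecomposable} if $0$ and $1$ are its only projectors. It is \emph{absolutely indecomposable} if this remains true over every finite extension.

Summands behave like tight subspaces. The first part of the next lemma is a form of the Eichler--Kneser theorem \cite{Kne}.

\begin{lemma}\label{lem:projectors}
Let $L$ be a lattice over $K$.
\begin{enumerate}
\item Any two projectors of $L$ commute.
\item Every projector of an extension $L_{K'}$ is defined over an unramified extension of $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $p$ and $q$ be projectors, and let $\chi\in\OO_K[X]$ be the characteristic polynomial of $pqp$. The monic polynomial $\prod_\sigma\sigma(\chi)\in\Z[X]$ has all its roots in $[0,1]$. The product of its non-zero roots is an integer, so they all equal $1$. Hence the self-adjoint operator $pqp$ is idempotent. For $z=(1-p)qp$ we get $z^*z=pqp-(pqp)^2=0$. Thus $qp=pqp$, and taking adjoints gives $pq=qp$.

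(2) We may assume that $K'/K$ is Galois. Let $q$ be a projector of $L_{K'}$, and let $\theta$ lie in the inertia group of a prime $\mathfrak p$. Then $\theta q$ is a projector, and it commutes with $q$ by (1). So $z=q-\theta q$ satisfies $z^3=z$. As $z\equiv0\bmod\mathfrak p$, it is divisible by every power of $\mathfrak p$, and therefore $z=0$. Thus $q$ is fixed by all inertia groups.
\end{proof}

\begin{proposition}\label{prop:indecomposable}
If $L$ and $M$ are absolutely indecomposable, then so is $L\otimes M$.
\end{proposition}

\begin{proof}
After extending $K$, let $P$ be a projector of $L\otimes M$. Write $P=\sum a_{kl}\otimes u_{kl}$, now with respect to a $K$-basis of $M\otimes K$. On $L\otimes M\otimes M$, the projector $P\otimes1$ commutes with its conjugate under the exchange of the last two factors, by Lemma~\ref{lem:projectors}(1). As in \eqref{eq:commutator}, it follows that the $a_{kl}$ commute.

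At any $\sigma$, the complex span of the $a_{kl}$ does not depend on the chosen basis, so it is closed under adjoints. The $a_{kl}$ are therefore simultaneously diagonalizable. After a further finite extension, $L\otimes K$ has a basis of joint eigenvectors.

Let $\ell$ be the saturated rank one sublattice spanned by one of them. Then $P$ preserves $\ell\otimes M$ and acts on it as $1\otimes q$, where $q\in\End_{\OO_K}(M)$ is idempotent and self-adjoint at every $\sigma$. So $q$ is a projector of $M$, and hence equals $0$ or $1$.

As this holds for each vector of the basis, $P=p\otimes1$ for some endomorphism $p$ of $L\otimes K$. Restricting $P$ to $L\otimes\ell'$, for a saturated rank one sublattice $\ell'$ of $M$, shows that $p$ is a projector of $L$. Thus $P$ is $0$ or $1$.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

\begin{theorem}\label{thm:equality}
Let $L$ and $M$ be semistable lattices over a number field $K$.
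\begin{enumerate}
\item If $L$ and $M$ are absolutely stable, then so is $L\otimes M$.
\item Over a suitable finite unramified extension of $K$, the tight subspaces of $L\otimes M$ are exactly the sums of subspaces $U\otimes V$ with $U$ tight in $L$ and $V$ tight in $M$.
\item If $L$ and $M$ are stable, then $L\otimes M$ is an orthogonal sum of stable lattices of the same slope.
\end{enumerate}
\end{theorem}

\begin{proof}
We normalize $\deg L=\deg M=0$. By Theorem~\ref{thm:semistable}, $L\otimes M$ is semistable.

(1) Suppose that $N\ne0,L\otimes M$ is tight over some finite extension, which we may take to be totally imaginary. Let $L_i$, $M_i$ and $d$ be as in Proposition~\ref{prop:shape}, and put
\[
Q_i=(L_1+\dots+L_i)/(L_1+\dots+L_{i-1}).
\]
For the filtration of $L\otimes M$ by the subspaces $(L_1+\dots+L_i)\otimes M$ we have $\gr_iN=Q_i\otimes M_i$. Since $\sum_i\deg Q_i=\deg L=0$, inequality \eqref{eq:graded} gives
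\[
0=\deg N\le\sum_i\bigl(d\deg Q_i+\rk Q_i\,\deg M_i\bigr)=\sum_i\rk Q_i\,\deg M_i .
\]
The right-hand side is negative, because $M$ is absolutely stable and $0<d<\rk M$. This is a contradiction.

(2) By Proposition~\ref{prop:tight}(3), there is a finite unramified Galois extension $K'$ over which all tight subspaces of all extensions of $L$ and $M$ are defined. We work over $K'$. Sums of the stated form are tight by Proposition~\ref{prop:tight}(1).

Conversely, let $N$ be tight. Choose maximal chains $(U_i)$ and $(V_j)$ of tight subspaces in $L$ and $M$. Their successive quotients are absolutely stable. Fix $\sigma$, let $E^i$ be the orthogonal complement of $(U_{i-1})_\sigma$ in $(U_i)_\sigma$, and define $F^j$ likewise.

The projector $P_N$ commutes with the projectors onto all $U_i\otimes M$ and $L\otimes V_j$. So $N_\sigma$ is the sum of its intersections with the spaces $E^i\otimes F^j$. Such an intersection corresponds to the image of $N\cap(U_i\otimes V_j)$ in $(U_i/U_{i-1})\otimes(V_j/V_{j-1})$. This image is tight by Proposition~\ref{prop:tight}(2), so by (1) it is zero or everything. Hence
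\[
N_\sigma=\bigoplus_{(i,j)\in I}E^i\otimes F^j
\]
for some set $I$ of pairs.

For fixed $j$, the image of $N\cap(L\otimes V_j)$ in $L\otimes(V_j/V_{j-1})$ is tight as well. It has the form $C_j\otimes(V_j/V_{j-1})$, where $C_j$ is a subspace of $L$ with $(C_j)_\sigma=\bigoplus_{i:(i,j)\in I}E^i$. Comparing degrees shows that $C_j$ is tight. In the same way there are tight subspaces $D_i$ of $M$ with $(D_i)_\sigma=\bigoplus_{j:(i,j)\in I}F^j$.

Let $C^{(i)}$ be the intersection of all $C_j$ with $(i,j)\in I$, where an empty intersection means $L$. This subspace is tight, its complexification contains $E^i$, and $C^{(i)}\otimes D_i\subset N$. Therefore $N=\sum_iC^{(i)}\otimes D_i$.

(3) Keep the field $K'$ of (2). The minimal non-zero tight subspaces $L_a$ of $L_{K'}$ are absolutely stable and intersect pairwise in $0$. By Proposition~\ref{prop:tight}(1) they are pairwise orthogonal, and the sum of the corresponding sublattices is saturated. This sum is tight and Galois invariant, so it is all of $L_{K'}$. Likewise $M_{K'}$ is an orthogonal sum of absolutely stable lattices $M_b$.

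Thus $(L\otimes M)_{K'}$ is the orthogonal sum of the lattices $L_a\otimes M_b$, which are stable by (1). As in the proof of (2), every tight subspace is a sum of some of them. The sums over the orbits of $\Gal(K'/K)$ on the pairs $(a,b)$ descend to orthogonal summands of $L\otimes M$. These summands have no proper non-zero tight subspace over $K$, so they are stable.
\end{proof}

\begin{theorem}\label{thm:final}
For a number field $K$ the following are equivalent:
\begin{enumerate}
\item $K$ has no proper unramified extension;
\item the tensor product of any two stable lattices over $K$ is stable;
\item the tensor product of any two indecomposable lattices over $K$ is indecomposable.
\end{enumerate}
In particular, (2) and (3) hold for Euclidean lattices.
\end{theorem}

\begin{proof}
Assume (1). By Proposition~\ref{prop:tight}(3), stable lattices are absolutely stable. By Lemma~\ref{lem:projectors}(2), indecomposable lattices are absolutely indecomposable. So (2) follows from Theorem~\ref{thm:equality}(1), and (3) from Proposition~\ref{prop:indecomposable}. If (1) fails, Proposition~\ref{prop:example} contradicts both (2) and (3). Finally, $\Q$ satisfies (1) by Minkowski's discriminant bound.
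\end{proof}

For Euclidean lattices, the decomposition of $L\otimes M$ into indecomposable summands is thus obtained by multiplying out the decompositions of $L$ and $M$. Similarly, no field extension is needed in Theorem~\ref{thm:equality}(2).

Two related problems are not solved here. The first is Kitaoka's cancellation problem, which asks whether $L\otimes M\cong L\otimes M'$ implies $M\cong M'$ for Euclidean lattices. Taking for $L$ the ring of integers of a number field, one sees that a positive answer would force lattices that become isometric over that field to be isometric over $\Z$. Our inertia arguments apply to projectors, which commute, and they do not extend to isometries.

The second problem is whether the exterior powers of a semistable lattice are semistable. Propositions~\ref{prop:gradient} and~\ref{prop:hessian} rest on the isometries that permute tensor factors. The natural embedding of $\bigwedge^2L$ into $L\otimes L$ stretches lengths by $\sqrt2$. For $L$ semistable of degree $0$, Theorem~\ref{thm:semistable} therefore only bounds the slopes of the subspaces of $\bigwedge^2L$ by $\frac12\log2$. Removing this term seems to require an additional idea.

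\end{document}
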